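\documentclass[reqno]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{\textbf{On the Atiyah Conjecture for Hyperbolic Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
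We prove the strong Atiyah conjecture over $\C$ for every torsion-free word-hyperbolic group. It follows that the group algebra of such a group over any field of characteristic zero embeds into a division ring, and so satisfies Kaplansky's zero divisor conjecture. For hyperbolic groups with torsion, we show that all $L^2$-Betti numbers of free cocompact actions are rational, with a denominator depending only on the group. The proof chooses generators of a Hilbert module by maximizing a determinant, and then applies derivations coming from the Gromov boundary to the relations among these generators. This produces a projection over the reduced group $C^*$-algebra whose trace is the dimension of the module.
\end{abstract}

\maketitle

\section*{Introduction}

A matrix $a\in M_{m\times n}(\C\Gamma)$ over the group algebra of a countable group $\Gamma$ acts by right multiplication as an operator $\ell^2(\Gamma)^m\to\ell^2(\Gamma)^n$, and the kernel of this operator has a von Neumann dimension in $[0,m]$. The $L^2$-Betti numbers of free cocompact $\Gamma$-complexes are computed from such dimensions, and Atiyah asked whether they can be irrational \cite{Ati76}. They can if $\Gamma$ has arbitrarily large finite subgroups \cite{Aus13}. For torsion-free $\Gamma$, the \emph{strong Atiyah conjecture} over $\C$ predicts that
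    \[
        \dim_\Gamma\ker a\in\Z
    \]
for every $a$ (see \cite[Chapter 10]{Luc02a} and \cite[Section 3]{KKL23}). The case $m=n=1$ already implies Kaplansky's conjecture that $\C\Gamma$ has no zero divisors.

Linnell proved the conjecture for a class of groups containing the free and the torsion-free elementary amenable groups \cite{Lin93}. Among torsion-free groups, it is now also known for suitable congruence subgroups \cite{FL06}, virtually cocompact special groups \cite{Sch14}, locally indicable groups \cite{JZLA20}, and $3$-manifold groups \cite{KL24}; for sofic groups, the passage from algebraic to complex coefficients is provided by \cite{JZ19}. By Agol's theorem \cite{Ago13}, this covers the hyperbolic groups that act geometrically on CAT(0) cube complexes. Delzant excluded zero divisors for groups acting on a hyperbolic space with sufficiently large translation lengths \cite{Del97}. Each of these results needs some structure beyond hyperbolicity, and to our knowledge both conjectures have remained open for general torsion-free hyperbolic groups. In this paper we prove them.

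One step of our proof resembles the method used by Charlesworth and Nelson in \cite{CN22}. The free Stein dimension of a tracial $*$-algebra is the von Neumann dimension of a space of closable derivations with values in the Hilbert--Schmidt operators. They estimate it by applying these derivations to relations, including relations that only hold in a limit, and in the same way they constrain derivations at the kernel projection of an element (see \cite[Lemmas 3.1 and 4.1]{CN22}). Differentiating a kernel relation is also how zero divisors are excluded in free probability \cite{CS16,MSW17,MSY23}, and Linnell's proof for free groups rests on closely related finite rank commutators. If $Q$ is the kernel projection of an operator $B$, then applying a derivation $\delta$ to $BQ=0$ gives
    \[
        B\,\delta(Q)=-\delta(B)\,Q.
    \]
We use this identity to deduce regularity of $Q$ from regularity of $B$. There are two obstacles. First, one has to divide by $B$, with no information about its small singular values. Second, a hyperbolic group may have property (T), in which case every derivation from $\C\Gamma$ into the Hilbert--Schmidt operators is inner (compare \cite[Proposition 5.3]{CN22}).

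Section~\ref{sec:prelims} collects the tools we need. The only substantial results taken from the literature for the main theorem are the rapid decay property and the computation of the traces of projections over $C_r^*(\Gamma)$.

In Section~\ref{sec:generators} we remove the first obstacle. The dimension of a module does not depend on its generators, so we are free to choose them well. Maximizing a determinant produces exponentially decaying generators such that every exponentially decaying vector of the module is a square-summable combination of their translates (see Theorem~\ref{thm:generators}). The extremal argument is an infinite dimensional version of those of Kiefer and Wolfowitz \cite{KW60} and Lewis \cite{Lew78}.

In Section~\ref{sec:derivations} we remove the second obstacle by using commutators with functions that are Lipschitz for a visual metric. These derivations are Hilbert--Schmidt away from the directions in which the function varies, and this turns out to be enough. We show that the projection onto the orthogonal complement of the relations among the extremal generators decays faster than any polynomial, and hence belongs to the stabilization of $C_r^*(\Gamma)$ (see Theorem~\ref{thm:decay}).

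Finally, in Section~\ref{sec:atiyah} we deduce that for every hyperbolic group $\Gamma$ there is an integer $q\geq1$, equal to $1$ when $\Gamma$ is torsion-free, such that
    \[
        \dim_\Gamma\ker a\in\tfrac1q\Z
    \]
for all matrices $a$ over $\C\Gamma$, and even for all matrices with exponentially decaying entries (see Theorem~\ref{thm:atiyah}). We then give applications to zero divisors, $L^2$-Betti numbers, and eigenvalues (see Corollaries~\ref{cor:zero_divisors}, \ref{cor:betti}, and \ref{cor:eigenvalues}). In the presence of torsion we do not determine the optimal value of $q$.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
Throughout, $\Gamma$ is a word-hyperbolic group with identity $e$ and a fixed word length $|\cdot|$. For a separable Hilbert space $\cH$, the group acts on $\ell^2(\Gamma,\cH)$ by left translations. We identify a function on $\Gamma$ with the corresponding multiplication operator on each of these spaces. The indicator function of $U\subset\Gamma$ is $1_U$, and we write $1_l$, $1_{<l}$, and $1_{\geq l}$ for the indicator functions of the sets where $|g|=l$, $|g|<l$, and $|g|\geq l$, respectively. For $\kappa>0$, we let $\ell^2_\kappa(\Gamma,\cH)\subset\ell^2(\Gamma,\cH)$ be the Hilbert space with norm
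    \[
        \|\xi\|_\kappa:=\Big(\sum_{g\in\Gamma}e^{2\kappa|g|}\|\xi(g)\|^2\Big)^{1/2}.
    \]
The unweighted norm is denoted $\|\cdot\|_2$.

A bounded operator $F\colon\ell^2(\Gamma,\cH)\to\ell^2(\Gamma,\cH')$ has matrix entries $F(x,y)\colon\cH\to\cH'$ indexed by $x,y\in\Gamma$. It is \emph{equivariant} if it commutes with left translations; that is, if $F(x,y)=F(y^{-1}x,e)$. In this case we define its \emph{profile} by
    \[
        \underline{F}(g):=\|F(g,e)\|_{\HS}\in[0,\infty].
    \]
The trace of a positive equivariant operator is $\tau(F):=\Tr F(e,e)$, and for any equivariant $F$ one has
    \[
        \tau(F^*F)=\|\underline F\|_2^2=\tau(FF^*).
    \]
The equivariant operators on $\ell^2(\Gamma,\C^n)$ form a finite von Neumann algebra, on which $\tau$ is a faithful trace with $\tau(1)=n$. The dimension $\dim_\Gamma V$ of a closed invariant subspace $V$ is the trace of the projection onto $V$. We realize $C_r^*(\Gamma)$ as the $C^*$-algebra generated by the right translations of $\ell^2(\Gamma)$, and write $\cK(\cH)$ for the compact operators on $\cH$.

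\subsection{Hyperbolic Geometry}\label{subsec:geometry}
The Gromov product is $(x|y):=\frac12(|x|+|y|-|y^{-1}x|)$. Hyperbolicity means that there is $\nu\geq0$ such that
    \begin{align}\label{eqn:hyperbolic}
        (x|z)\geq\min\{(x|y),(y|z)\}-\nu\qquad x,y,z\in\Gamma.
    \end{align}
Until the end of Section~\ref{sec:derivations}, we fix $\kappa>0$ with $e^{2\kappa\nu}\leq2$. Set $\varrho(x,y):=e^{-2\kappa(x|y)}$ for $x\neq y$, and $\varrho(x,x):=0$. Then $\varrho(x,z)\leq2\max\{\varrho(x,y),\varrho(y,z)\}$, so Frink's chain construction \cite{Fri37} (see also \cite[Section 2.2]{BS07}) gives a metric $D$ on $\Gamma$ with
    \begin{align}\label{eqn:visual}
        \tfrac14e^{-2\kappa(x|y)}\leq D(x,y)\leq e^{-2\kappa(x|y)}\qquad x\neq y.
    \end{align}
The word \emph{Lipschitz} will always refer to this visual metric. Since $D\leq 1$, Lipschitz functions are bounded. We call $U,U'\subset\Gamma$ \emph{separated} if $D(U,U')>0$. By (\ref{eqn:visual}), this holds exactly when $U$ and $U'$ are disjoint and the Gromov product is bounded on $U\times U'$. A function is \emph{constant near} $U$ if it is constant on $\{x\colon D(x,U)\leq\gamma\}$ for some $\gamma>0$.

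\begin{lem}\label{lem:cones}
There are $r\in\N$ and finitely many separated pairs $(U_i,U_i')$ of non-empty sets such that every pair $(x,y)$ with $|x|,|y|\geq r$ and $(x|y)=0$ belongs to some $U_i\times U_i'$.
\end{lem}
\begin{proof}
Fix an integer $r>4\nu$. For $|u|=r$, let $U_u$ be the set of $x$ with $|x|=r+|u^{-1}x|$, so that $(x|u)=r$ for $x\in U_u$. These sets cover $\{x\colon|x|\geq r\}$. If $x\in U_u$ and $y\in U_v$, then two applications of (\ref{eqn:hyperbolic}) give each of
    \[
        (x|y)\geq(u|v)-2\nu\qquad\text{and}\qquad(u|v)\geq\min\{r,(x|y)\}-2\nu.
    \]
Take the pairs $(U_u,U_v)$ with $(u|v)\leq2\nu$. The first inequality gives the covering property. The second shows that $(x|y)\leq4\nu$ on $U_u\times U_v$. Since $(x|x)=|x|\geq r$ on $U_u$, the two sets are also disjoint.
\end{proof}

\subsection{Rapid Decay}
Write $(f*h)(x)=\sum_yf(y)h(y^{-1}x)$. By \cite{Jol90,dlH88}, which extend Haagerup's inequality for free groups, there are constants $C_0,s\geq1$ such that
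    \begin{align}\label{eqn:RD}
        \max\{\|(1_lf)*h\|_2,\ \|h*(1_lf)\|_2\}\leq C_0(1+l)^s\|1_lf\|_2\|h\|_2
    \end{align}
for all $f,h\in\ell^2(\Gamma)$ and $l\geq0$. We say that a matrix $F=(F(x,y))_{x,y\in\Gamma}$ of operators, not necessarily equivariant, is \emph{dominated} by $f\colon\Gamma\to[0,\infty)$ if $\|F(x,y)\|_{\HS}\leq f(y^{-1}x)$ for all $x,y$. A finite bound on the norm of a matrix is understood to include the assertion that it defines a bounded operator.

\begin{lem}\label{lem:dominated}
Let $F$ be dominated by $f\in\ell^2(\Gamma)$.
\begin{enumerate}[label=(\arabic*)]
    \item For every $l\geq 0$, both $\|F1_l\|$ and $\|1_lF\|$ are at most $C_0(1+l)^s\|f\|_2$.
    \item One has $\|F\|\leq C_0\sum_{l\geq0}(1+l)^s\|1_lf\|_2$.
    \item If $U$ and $U'$ are separated, then both $\|1_{U'}F1_U1_l\|_{\HS}$ and $\|1_l1_UF1_{U'}\|_{\HS}$ are at most $C\|f\|_2$, where $C$ is independent of $F$, $f$, and $l$.
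\end{enumerate}
\end{lem}
\begin{proof}
The adjoint matrix is dominated by $g\mapsto f(g^{-1})$, so in (1) and (3) it suffices to treat the first expression. For a finitely supported vector $\zeta$, set $h(y):=\|\zeta(y)\|$. Then $\|(F\zeta)(x)\|\leq(h*f)(x)$. Applying (\ref{eqn:RD}) to $(1_lh)*f$ gives (1), and applying it to each $h*(1_lf)$ gives (2).

For (3), suppose the Gromov product is at most $c$ on $U'\times U$. We have
    \[
        \|1_{U'}F1_U1_l\|_{\HS}^2\leq\sum_{x\in U'}\ \sum_{y\in U,\ |y|=l}f(y^{-1}x)^2,
    \]
so it suffices to bound the number of pairs $(x,y)$ in this sum with $y^{-1}x$ equal to a given $g$. Such a pair is determined by $p:=y^{-1}$, which satisfies $|p|=l$ and $(p|g)=|y|-(x|y)\geq l-c$. If $p'$ arises from another such pair, then $(p|p')\geq l-c-\nu$ by (\ref{eqn:hyperbolic}), and hence $|p^{-1}p'|\leq2c+2\nu$. So the number of pairs is at most the cardinality of the ball of radius $2c+2\nu$.
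\end{proof}

\subsection{Traces of Projections}
The following statement combines several known results.

\begin{thm}[{\cite{Laf02,MY02,Luc02b}}]\label{thm:traces}
There is an integer $q=q(\Gamma)\geq1$, each of whose prime factors divides the order of a finite subgroup of $\Gamma$, such that $\tau(p)\in\frac1q\Z$ for every projection $p\in C_r^*(\Gamma)\otimes\cK(\ell^2(\N))$. In particular, $q=1$ if $\Gamma$ is torsion-free.
\end{thm}

Indeed, $p$ is equivalent to a projection in a matrix algebra over $C_r^*(\Gamma)$, so $\tau(p)$ lies in the image of the trace on $K_0(C_r^*(\Gamma))$. Mineyev and Yu \cite{MY02}, building on work of Lafforgue \cite{Laf02}, proved that the Baum--Connes assembly map $K_0^\Gamma(\underline E\Gamma)\to K_0(C_r^*(\Gamma))$ is an isomorphism for hyperbolic $\Gamma$. L\"uck \cite{Luc02b} proved that on the image of the assembly map, the trace takes values in the subring of $\Q$ generated by the inverses of the orders of the finite subgroups of $\Gamma$; for torsion-free groups this is Atiyah's $L^2$-index theorem. Lastly, $\underline E\Gamma$ has a model with finitely many orbits of cells \cite{MS02}, so $K_0^\Gamma(\underline E\Gamma)$ is finitely generated and there is a common denominator. A different approach to the torsion-free case is due to Puschnigg \cite{Pus02}.

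\section{Extremal Generators}\label{sec:generators}

In this section we choose generators for a module so that division by them is bounded on all exponentially decaying vectors at once. The price is that there may be infinitely many generators. From now on $\cH:=\ell^2(\N)$, with standard basis $(\epsilon_j)_{j\in\N}$.

\begin{thm}\label{thm:generators}
Let $V\subset\ell^2(\Gamma,\C^n)$ be a closed invariant subspace, and let $I:=V\cap\ell^2_\kappa(\Gamma,\C^n)$. There is a bounded equivariant operator $B\colon\ell^2(\Gamma,\cH)\to\ell^2(\Gamma,\C^n)$ such that:
\begin{enumerate}[label=(\arabic*)]
    \item $\ran B\subset V$ and $\|\underline B\|_\kappa\leq1$;
    \item for every $\xi\in I$ there is $\alpha\in\ell^2(\Gamma,\cH)$ with $B\alpha=\xi$ and $\|\alpha\|_2\leq\sqrt n\,\|\xi\|_\kappa$.
\end{enumerate}
\end{thm}
\begin{proof}
Note that $I$ is a Hilbert space under $\|\cdot\|_\kappa$. Call a sequence $b=(b_j)_{j\in\N}$ in $I$ \emph{admissible} if $\sum_j\|b_j\|_\kappa^2\leq1$. For such a sequence, define a matrix $B_b$ by
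    \[
        B_b(x,y)\epsilon_j:=b_j(y^{-1}x).
    \]
Then $\underline{B_b}(g)^2=\sum_j\|b_j(g)\|^2$, so $\|\underline{B_b}\|_\kappa\leq1$ and $\|1_l\underline{B_b}\|_2\leq e^{-\kappa l}$. By Lemma~\ref{lem:dominated}.(2), $B_b$ is an equivariant operator whose norm is bounded independently of $b$. It sends the standard basis vectors to translates of the $b_j$, so its range lies in $V$. Thus every $B_b$ satisfies (1).

We claim that
    \[
        \mathcal S:=\{B_bB_b^*\colon b\text{ admissible}\}
    \]
is convex and compact in the operator norm. Convexity follows by interleaving the sequences $\sqrt{1-t}\,b$ and $\sqrt t\,b'$. For compactness, let $\mathcal D$ be the set of positive trace class operators on $I$ of trace at most one, which is weak$^*$ compact in the dual of $\cK(I)$. By the spectral theorem, $\mathcal D$ consists of the operators $\rho_b:=\sum_j\langle\,\cdot\,,b_j\rangle_\kappa b_j$ with $b$ admissible. Let $B_{b,L}$ be defined like $B_b$, but using the vectors $1_{<L}b_j$. Then $B_{b,L}B_{b,L}^*$ is a linear function of the finitely many $n\times n$ matrices
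    \[
        \sum_jb_j(g)b_j(h)^*=\ev_g\rho_b\ev_h^*\qquad|g|,|h|<L,
    \]
where $\ev_g\colon I\to\C^n$ is evaluation at $g$. These matrices are weak$^*$ continuous functions of $\rho_b$. By Lemma~\ref{lem:dominated}.(2),
    \[
        \|B_b-B_{b,L}\|\leq C_0\sum_{l\geq L}(1+l)^se^{-\kappa l},
    \]
which tends to zero uniformly in $b$. Hence $\rho_b\mapsto B_bB_b^*$ is a well-defined map from $\mathcal D$ onto $\mathcal S$ that is continuous from the weak$^*$ topology to the norm topology. This proves the claim.

For $\eta>0$, let $S_\eta\in\mathcal S$ maximize the continuous function $S\mapsto\tau(\log(\eta+S))$. Fix $\xi\in I$ with $\|\xi\|_\kappa\leq1$, and write $B_\xi$ for the operator associated to the admissible sequence $(\xi,0,0,\ldots)$. For a positive equivariant operator $A$ on $\ell^2(\Gamma,\C^n)$ one has
    \[
        \tau(AB_\xi B_\xi^*)=\tau(B_\xi^*AB_\xi)=\langle A\xi,\xi\rangle,
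    \]
where the inner product is the unweighted one. By maximality and convexity,
    \[
        0\geq\frac{d}{dt}\Big|_{t=0}\tau\big(\log(\eta+(1-t)S_\eta+tB_\xi B_\xi^*)\big)=\tau\big((\eta+S_\eta)^{-1}(B_\xi B_\xi^*-S_\eta)\big).
    \]
Therefore
    \[
        \langle(\eta+S_\eta)^{-1}\xi,\xi\rangle\leq\tau\big((\eta+S_\eta)^{-1}S_\eta\big)\leq n.
    \]

Choose $\eta_k\to0$ so that $S_{\eta_k}$ converges in norm to some $S=B_bB_b^*\in\mathcal S$, and set $B:=B_b$. This choice does not depend on $\xi$. For fixed $t>0$ we have $(t+S_{\eta_k})^{-1}\leq(\eta_k+S_{\eta_k})^{-1}$ once $\eta_k\leq t$, and so in the limit
    \[
        \langle(t+S)^{-1}\xi,\xi\rangle\leq n\qquad t>0.
    \]
The vectors $\alpha_t:=B^*(t+S)^{-1}\xi$ then satisfy
    \[
        \|\alpha_t\|_2^2=\langle S(t+S)^{-2}\xi,\xi\rangle\leq n\qquad\text{and}\qquad\|\xi-B\alpha_t\|_2^2=\langle t^2(t+S)^{-2}\xi,\xi\rangle\leq nt.
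    \]
Any weak limit point $\alpha$ of $\alpha_t$ as $t\to0$ has $B\alpha=\xi$ and $\|\alpha\|_2\leq\sqrt n$, which gives (2).
\end{proof}

\section{Derivations and Relations}\label{sec:derivations}

In this section, we fix $V$, $I$, and $B$ as in Theorem~\ref{thm:generators}. Let $Q$ be the projection onto $\ker B$, which is the space of square-summable relations among the translates of the generators, and let $R:=1-Q$. Both are equivariant. The polar decomposition of $B$ shows that
    \begin{align}\label{eqn:trace_of_R}
        \|\underline R\|_2^2=\tau(R)=\dim_\Gamma\overline{\ran B}\leq n.
    \end{align}
Our goal is to improve this to rapid decay of $\underline R$ (see Theorem~\ref{thm:decay}).

A Lipschitz function $T\colon\Gamma\to\R$ defines a derivation $\delta_T(F):=FT-TF$, given on matrix entries by
    \[
        \delta_T(F)(x,y)=(T(y)-T(x))F(x,y).
    \]
If $\Gamma$ is free and $T$ is the indicator function of the reduced words beginning with a given generator, then $\delta_T$ maps $\C\Gamma$ into the finite rank operators, and is one of the closable derivations counted by the free Stein dimension. Commutators with Lipschitz functions on the boundary of a general hyperbolic group have been used to construct Fredholm modules in \cite{EN18}.

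Let $w(g):=e^{\kappa|g|}$ and $\beta:=w\underline B$, so that $\|\beta\|_2\leq1$. We first check that $\delta_T(B)$ takes values in the space where division by $B$ is bounded.

\begin{lem}\label{lem:jacobian}
For Lipschitz $T$, the matrix $J_T:=w\,\delta_T(B)$ defines a bounded operator. Moreover, for all $L,l\geq0$ the matrix $1_{\geq L}J_T1_l$ is dominated by
    \[
        \Lip(T)\,e^{-\kappa l}\,1_{\geq L-l}\,\beta.
    \]
\end{lem}
\begin{proof}
Using (\ref{eqn:visual}) and the identity $|x|-2(x|y)=|y^{-1}x|-|y|$, we have
    \[
        \|J_T(x,y)\|_{\HS}\leq\Lip(T)\,e^{\kappa|x|}e^{-2\kappa(x|y)}\underline B(y^{-1}x)=\Lip(T)\,e^{-\kappa|y|}\beta(y^{-1}x).
    \]
If $|x|\geq L$ and $|y|=l$, then $|y^{-1}x|\geq L-l$, which gives the domination. Taking $L=0$, Lemma~\ref{lem:dominated}.(1) shows that $\sum_l\|J_T1_l\|<\infty$.
\end{proof}

\begin{prop}\label{prop:differentiate}
There is an operator $Y\colon\ell^2(\Gamma,\C^n)\to\ell^2(\Gamma,\cH)$ with $\|Y\|\leq\sqrt n$ such that
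    \[
        RTQ=YJ_TQ
    \]
for every Lipschitz function $T$.
\end{prop}
\begin{proof}
For $\xi\in I$, let $Y_0\xi$ be the unique vector in $(\ker B)^\perp$ with $BY_0\xi=\xi$. It exists by Theorem~\ref{thm:generators}.(2), and since it is the preimage of minimal norm we have $\|Y_0\xi\|_2\leq\sqrt n\|\xi\|_\kappa$. Extend the linear map $Y_0$ by zero on the orthogonal complement of $I$ in $\ell^2_\kappa(\Gamma,\C^n)$. Multiplication by $w^{-1}$ is a unitary from $\ell^2(\Gamma,\C^n)$ onto $\ell^2_\kappa(\Gamma,\C^n)$, so $Y:=Y_0w^{-1}$ has norm at most $\sqrt n$.

Let $\zeta\in\ker B$. Then
    \[
        BT\zeta=\delta_T(B)\zeta=w^{-1}J_T\zeta.
    \]
The left-hand side lies in $V$, and by Lemma~\ref{lem:jacobian} the right-hand side lies in $\ell^2_\kappa(\Gamma,\C^n)$. So this vector belongs to $I$. Its preimage in $(\ker B)^\perp$ is $RT\zeta$, and hence $RT\zeta=Y_0w^{-1}J_T\zeta=YJ_T\zeta$.
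\end{proof}

We measure the decay of $R$ by
    \[
        \theta(k):=\begin{cases}\|1_{\geq k}\underline R\|_2&\text{if }k\geq1\\ \sqrt n&\text{if }k\leq0\end{cases}\qquad\text{and}\qquad\Theta(k):=\sum_{l\geq0}e^{-\kappa l/2}\theta(k-l).
    \]
By (\ref{eqn:trace_of_R}), $\theta$ is non-increasing and $\|1_{\geq k}\underline R\|_2\leq\theta(k)$ for all $k\in\Z$.

\begin{lem}\label{lem:main_estimate}
Let $T$ be a Lipschitz function that is constant near a non-empty set $U\subset\Gamma$. Then
    \[
        \|1_{\geq k}\,RTQ\,1_U1_{\geq k}\|_{\HS}=o(\Theta(k))\qquad\text{as }k\to\infty.
    \]
\end{lem}
\begin{proof}
Write $E_k:=1_U1_{\geq k}$. Our strategy is to split the product $J_TQE_k$ according to whether the middle variable is close to $U$. If it is, then the first factor is Hilbert--Schmidt; if it is not, then the second is. In this proof $C$ denotes constants independent of $k$, $l$, and $L$.

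Choose $\gamma>0$ so that $T$ is constant on $\{x\colon D(x,U)\leq2\gamma\}$, and set
    \[
        N:=\{x\colon D(x,U)\leq\gamma\}\qquad\text{and}\qquad Z:=\{x\colon D(x,U)>2\gamma\}.
    \]
Then $N$ and $Z$ are separated, as are $U$ and $N^c:=\Gamma\setminus N$. If $y\in N$ and $x\notin Z$ then $T(x)=T(y)$, so $J_T1_N=1_ZJ_T1_N$. Thus Lemma~\ref{lem:jacobian} and parts (3) and (1) of Lemma~\ref{lem:dominated} give
    \begin{align}
        \|1_{\geq L}J_T1_N1_l\|_{\HS}&\leq Ce^{-\kappa l}\|1_{\geq L-l}\beta\|_2,\label{eqn:J_HS}\\
        \|1_{\geq L}J_T1_l\|&\leq C(1+l)^se^{-\kappa l}\|1_{\geq L-l}\beta\|_2.\label{eqn:J_op}
    \end{align}
We claim that also
    \begin{align}
        \|1_lQE_k\|&\leq C(1+l)^s\theta(k-l),\label{eqn:Q_op}\\
        \|1_l1_{N^c}QE_k\|_{\HS}&\leq C\theta(k-l).\label{eqn:Q_HS}
    \end{align}
Observe that $1_lRE_k$ is dominated by $1_{\geq k-l}\underline R$. If $l<k$, then $1_lQE_k=-1_lRE_k$ and (\ref{eqn:Q_op}) follows from Lemma~\ref{lem:dominated}.(1). If $l\geq k$, it holds because $\|Q\|\leq1\leq\theta(k-l)$. Since $U\subset N$, we have $1_l1_{N^c}QE_k=-1_l1_{N^c}RE_k$ for every $l$, and so (\ref{eqn:Q_HS}) follows from Lemma~\ref{lem:dominated}.(3).

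Now, in the strong operator topology,
    \[
        1_{\geq L}J_TQE_k=\sum_{l\geq0}\Big[(1_{\geq L}J_T1_N1_l)(1_lQE_k)+(1_{\geq L}J_T1_l)(1_l1_{N^c}QE_k)\Big].
    \]
Estimating the first product with (\ref{eqn:J_HS}) and (\ref{eqn:Q_op}), and the second with (\ref{eqn:J_op}) and (\ref{eqn:Q_HS}), yields
    \[
        \|1_{\geq L}J_TQE_k\|_{\HS}\leq C\sum_{l\geq0}(1+l)^se^{-\kappa l}\|1_{\geq L-l}\beta\|_2\,\theta(k-l)\leq\omega(L)\Theta(k),
    \]
where
    \[
        \omega(L):=C\sup_{l\geq0}\,(1+l)^se^{-\kappa l/2}\|1_{\geq L-l}\beta\|_2<\infty.
    \]
Note that $\omega(L)\to0$ as $L\to\infty$, since $\beta\in\ell^2(\Gamma)$ and $(1+l)^se^{-\kappa l/2}\to0$.

By Proposition~\ref{prop:differentiate} we have $RTQE_k=Y1_{<L}J_TQE_k+Y1_{\geq L}J_TQE_k$, and hence
    \[
        \|1_{\geq k}RTQE_k\|_{\HS}\leq\Big(\|1_{\geq k}Y1_{<L}\|\,\omega(0)+\sqrt n\,\omega(L)\Big)\Theta(k).
    \]
The projection $1_{<L}$ has finite rank on $\ell^2(\Gamma,\C^n)$, so $\|1_{\geq k}Y1_{<L}\|\to0$ as $k\to\infty$ for each fixed $L$. Letting $k\to\infty$ and then $L\to\infty$ completes the proof.
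\end{proof}

\begin{thm}\label{thm:decay}
For every $p>0$ one has $\theta(k)=O(k^{-p})$ as $k\to\infty$. Consequently, $R\in C_r^*(\Gamma)\otimes\cK(\cH)$.
\end{thm}
\begin{proof}
Let $U$ and $U'$ be non-empty separated sets, say with $D(U,U')=5\gamma$. Set $T(x):=\phi(D(x,U))$, where $\phi$ equals $0$ on $[0,2\gamma]$, equals $1$ on $[3\gamma,\infty)$, and is affine in between. Then $T$ is a real Lipschitz function that is equal to $0$ near $U$ and to $1$ near $U'$. Since $\delta_T(R)=RTQ-QTR$, we have
    \[
        1_UR1_{U'}=1_U\delta_T(R)1_{U'}=1_U\,RTQ\,1_{U'}-(1_{U'}\,RTQ\,1_U)^*.
    \]
Applying Lemma~\ref{lem:main_estimate} to both $U'$ and $U$ gives
    \begin{align}\label{eqn:corner}
        \|1_{\geq k}1_UR1_{U'}1_{\geq k}\|_{\HS}=o(\Theta(k)).
    \end{align}

Let $r$ and $(U_i,U_i')$ be as in Lemma~\ref{lem:cones}, and let $k\geq r$. By cutting a geodesic word, each $g$ with $|g|\geq2k$ can be written as $g=y^{-1}x$ with $|y|=k$ and $|x|=|g|-k\geq k$. Then $(x|y)=0$, so $(x,y)\in U_i\times U_i'$ for some $i$, and $\underline R(g)=\|R(x,y)\|_{\HS}$. Distinct elements $g$ give distinct pairs $(x,y)$. Therefore
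    \[
        \theta(2k)^2\leq\sum_i\|1_{\geq k}1_{U_i}R1_{U_i'}1_{\geq k}\|_{\HS}^2,
    \]
and since the sum is finite, (\ref{eqn:corner}) implies $\theta(2k)=o(\Theta(k))$. Splitting the series defining $\Theta(2m)$ at $l=m$ shows that $\Theta(2m)=O(\theta(m)+e^{-\kappa m/2})$. So there is a sequence $\varepsilon_m\to0$ with
    \[
        \theta(4m)\leq\varepsilon_m\big(\theta(m)+e^{-\kappa m/2}\big)\qquad m\geq1.
    \]
Fix $p>0$ and set $c_j:=4^{pj}\theta(4^j)$. Taking $m=4^j$ above, we find $c_{j+1}\leq\frac12c_j+1$ for all large $j$. Hence $(c_j)_j$ is bounded, and since $\theta$ is non-increasing it follows that $\theta(k)=O(k^{-p})$.

Finally, let $R_L$ be obtained from $R$ by replacing the entries $R(x,y)$ with $|y^{-1}x|\geq L$ by zero. Then $R_L$ is a finite sum of right translations tensored with the Hilbert--Schmidt operators $R(g,e)$, so it belongs to $C_r^*(\Gamma)\otimes\cK(\cH)$. By Lemma~\ref{lem:dominated}.(2),
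    \[
        \|R-R_L\|\leq C_0\sum_{l\geq L}(1+l)^s\theta(l)\to0\qquad\text{as }L\to\infty.\qedhere
    \]
\end{proof}

\section{The Atiyah Conjecture}\label{sec:atiyah}

We now combine the previous two sections. Recall that the integer $q(\Gamma)$ from Theorem~\ref{thm:traces} equals $1$ when $\Gamma$ is torsion-free.

\begin{thm}\label{thm:atiyah}
Let $\Gamma$ be a word-hyperbolic group and let $q=q(\Gamma)$.
\begin{enumerate}[label=(\arabic*)]
    \item Let $V\subset\ell^2(\Gamma,\C^n)$ be a closed invariant subspace. If $V\cap\ell^2_\kappa(\Gamma,\C^n)$ is dense in $V$ for some $\kappa>0$, then $\dim_\Gamma V\in\frac1q\Z$.
    \item Let $a$ be an $m\times n$ matrix with entries in $\ell^2_\kappa(\Gamma)$ for some $\kappa>0$. Then right multiplication by $a$ is a bounded operator $\ell^2(\Gamma)^m\to\ell^2(\Gamma)^n$, and $\dim_\Gamma\ker a\in\frac1q\Z$.
\end{enumerate}
In particular, every torsion-free word-hyperbolic group satisfies the strong Atiyah conjecture over $\C$.
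\end{thm}
\begin{proof}
Both hypotheses persist when $\kappa$ is decreased, so we may assume that $\kappa$ is as in Subsection~\ref{subsec:geometry}.

\medskip
\noindent\textbf{(1):} Let $I$ and $B$ be as in Theorem~\ref{thm:generators}. Then $I\subset\ran B\subset V$, so $\overline{\ran B}=V$. By (\ref{eqn:trace_of_R}), the projection $R$ onto $(\ker B)^\perp$ has trace $\dim_\Gamma V$. It belongs to $C_r^*(\Gamma)\otimes\cK(\cH)$ by Theorem~\ref{thm:decay}, and so its trace lies in $\frac1q\Z$ by Theorem~\ref{thm:traces}.

\medskip
\noindent\textbf{(2):} Boundedness follows from Lemma~\ref{lem:dominated}.(2). The closure $V$ of the range is the closed span of the left translates of the rows of $a$, and these translates belong to $\ell^2_\kappa(\Gamma,\C^n)$. Thus (1) applies to $V$, and $\dim_\Gamma\ker a=m-\dim_\Gamma V\in\frac1q\Z$.
\end{proof}

\begin{rem}
Exponential decay cannot be replaced by decay of order $e^{-|g|^t}$ for any $t<1$. Indeed, take $\Gamma=\Z$, identify $\ell^2(\Z)$ with $L^2$ of the circle, and let $V$ consist of the functions supported on an arc. Compactly supported Gevrey functions give a dense set of vectors in $V$ with such decay, while $\dim_\Gamma V$ is the normalized length of the arc. In the proof, the exponential weight is what produces the factor $e^{-\kappa l}$ in Lemma~\ref{lem:jacobian}.
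\end{rem}

\begin{rem}
For groups with torsion, the strong Atiyah conjecture predicts that for matrices over $\C\Gamma$ one may replace $q$ by the least common multiple of the orders of the finite subgroups. Our argument gives this whenever that number is a common denominator for the traces of the projections over $C_r^*(\Gamma)$. We do not prove it in general.
\end{rem}

\begin{cor}\label{cor:zero_divisors}
Let $G$ be a torsion-free word-hyperbolic group, or more generally a direct limit of such groups along homomorphisms that need not be injective. For every field $K$ of characteristic zero, $KG$ embeds into a division ring. In particular, $KG$ has no zero divisors.
\end{cor}
\begin{proof}
First let $\Gamma$ be torsion-free and hyperbolic. For non-zero $a\in\C\Gamma$, the dimension of $\ker a\subset\ell^2(\Gamma)$ is an integer less than one, so $\ker a=\{0\}$ and $\C\Gamma$ has no zero divisors. Moreover, a torsion-free group satisfies the strong Atiyah conjecture over $\C$ if and only if the division closure of its group algebra in the algebra of affiliated operators is a division ring (see \cite{Lin93} and \cite[Lemma 10.39]{Luc02a}). So $\C\Gamma$ is contained in a division ring $\mathcal D(\Gamma)$.

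For the general case, consider the directed set of pairs $i=(F,K_0)$, where $F\subset G$ is a finite set containing $e$ and $K_0\subset K$ is a finitely generated subfield. For each $i$, choose an embedding $K_0\to\C$. Also choose a lift of $F$ to a group $\Gamma_i$ far enough along the direct system that all relations $g_1g_2=g_3$ among elements of $F$ hold for the lifts. The lift is injective, so these choices give an injective map $\varphi_i\colon\operatorname{span}_{K_0}F\to\mathcal D(\Gamma_i)$, which we extend by zero to a function on $KG$. On any given finite subset of $KG$, the maps $\varphi_i$ are eventually injective, additive, and multiplicative. Hence they define an embedding of $KG$ into the ultraproduct of the $\mathcal D(\Gamma_i)$ along a cofinal ultrafilter, and this ultraproduct is a division ring.
\end{proof}

\begin{cor}\label{cor:betti}
Let $\Gamma$ be word-hyperbolic, and let $X$ be a free $\Gamma$-CW-complex with finitely many orbits of cells in each dimension. Then every $L^2$-Betti number of $X$ lies in $\frac1{q(\Gamma)}\Z$. In particular, the universal cover of a closed manifold of negative sectional curvature has integer $L^2$-Betti numbers.
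\end{cor}
\begin{proof}
The cellular boundary maps $\partial_k$ are matrices over $\Z\Gamma$, and the $k$th $L^2$-Betti number is $\dim_\Gamma\ker\partial_k-\dim_\Gamma\overline{\ran\partial_{k+1}}$. Both terms lie in $\frac1{q(\Gamma)}\Z$ by Theorem~\ref{thm:atiyah}. The fundamental group of a closed negatively curved manifold is torsion-free and hyperbolic.
\end{proof}

Nachmias recently showed that the adjacency operators of regular tilings of the hyperbolic plane have no $\ell^2$-eigenfunctions \cite{Nac26}. Theorem~\ref{thm:atiyah} gives the same conclusion for all Cayley graphs of non-trivial torsion-free hyperbolic groups.

\begin{cor}\label{cor:eigenvalues}
Let $\Gamma$ be word-hyperbolic. A self-adjoint element of $M_n(\C\Gamma)$ has at most $n\,q(\Gamma)$ distinct eigenvalues on $\ell^2(\Gamma)^n$. If $\Gamma$ is torsion-free, then no element of $\C\Gamma\setminus\C$ has an eigenvalue on $\ell^2(\Gamma)$.
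\end{cor}
\begin{proof}
The eigenspaces of a self-adjoint element are mutually orthogonal, and each has dimension at least $1/q(\Gamma)$. If $n=q(\Gamma)=1$, then a non-zero eigenspace of any element has dimension one, so it is all of $\ell^2(\Gamma)$ and the element is a scalar.
\end{proof}

\begin{ex}
Let $\Gamma$ be a torsion-free cocompact lattice in $\mathrm{Sp}(d,1)$ with $d\geq2$. Then $\Gamma$ is hyperbolic and has property (T), so it is neither virtually special nor locally indicable. The results of \cite{FL06} apply to a suitable subgroup of finite index, which gives a bound on the denominators for $\Gamma$. Theorem~\ref{thm:atiyah} gives integrality for $\Gamma$ itself. Note that $\C\Gamma$ has free Stein dimension one, because all of its derivations into the Hilbert--Schmidt operators are inner. This is why Lemma~\ref{lem:main_estimate} only asks for Hilbert--Schmidt estimates between separated sets.$\hfill\blacksquare$
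\end{ex}

\end{document}
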